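\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Explosion of vector-valued stochastic heat equations]{The critical exponent for explosion of vector-valued stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study explosion for the $\R^n$-valued stochastic heat equation $\partial_tu=\frac12\Delta u+|u|^\gamma\dot W$ on the circle, driven by space-time white noise. For $n=1$ the critical exponent is $3/2$, by work of Mueller and of Salins. We prove that for every $n\geq2$ it equals $1$: if $\gamma>1$, then every nonzero solution explodes almost surely. The main case is $n=2$, where the corresponding ordinary stochastic differential equation does not explode for any $\gamma$. For $n\geq3$ we also give an integral test for explosion. It shows that the known growth condition $|u|(\log|u|)^{1/4}$ for global existence is sharp for systems.
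\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Heat Equations with Superlinear Noise}

We consider a random field $u_t(x)$ with values in $\R^n$, indexed by a time $t\geq0$ and a point $x$ of the circle $\T=\R/\Z$. Informally, it evolves under two mechanisms:
\begin{itemize}
\item Each of the $n$ components diffuses along the circle.
\item At each point the field receives independent kicks in uniformly distributed directions. Their strength $\sigma(u_t(x))$ depends on the local value of the field.
\end{itemize}
This leads to the stochastic heat equation
\begin{equation}\label{e:she}
\partial_tu=\tfrac12\Delta u+\sigma(u)\dot W,\qquad t\geq0,\ x\in\T,
\end{equation}
where $\sigma:\R^n\to[0,\infty)$ and $\dot W$ is a vector of $n$ independent space-time white noises. The basic example is $\sigma(u)=|u|^\gamma$. There is no drift, so only the noise can make a solution infinite in finite time.

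Two special cases are well understood. For $n=1$, Mueller \cite{Mu91} proved that nonnegative solutions are global if $1\leq\gamma<3/2$. Mueller and Sowers \cite{MS93} found explosion for large $\gamma$, and Mueller \cite{Mu00} extended this to all $\gamma>3/2$. Salins \cite{Sa25} showed that solutions are global at $\gamma=3/2$. If instead we remove the space variable, we obtain the equation $\dx X=|X|^\gamma\dx B$ in $\R^n$. Its solutions are time-changed Brownian motions. They never explode if $n\leq2$, and if $n\geq3$ the nonzero ones explode for every $\gamma>1$.

Global existence up to the exponent $3/2$ rests on positivity, which makes the $L^1$ norm of the solution a nonnegative local martingale. Arguments that use only the size of $\sigma$ stop much earlier. Dalang, Khoshnevisan and Zhang \cite{DKZ19} require $\sigma(u)=o(|u|(\log|u|)^{1/4})$, and related conditions of Osgood type appear in Salins \cite{Sa22} and in Chen, Foondun, Huang and Salins \cite{CFHS25}. Milesis and Salins \cite{MiS26} prove global existence for systems with a control of mass. Recent explosion results, such as that of Salins and Zhang \cite{SZ26}, concern scalar equations with a superlinear drift. As far as we know, the following question has not been answered:
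\begin{itemize}
\item[] How fast may the noise coefficient of a system grow before its solutions explode? In particular, does the exponent $3/2$ survive when there is more than one component?
\end{itemize}
Theorem \ref{t:main} shows that it does not. Already with two components, every superlinear power causes explosion. Theorem \ref{t:test} locates the boundary on the logarithmic scale when $n\geq3$.

Section \ref{s:def} contains the definitions, Section \ref{s:scalar} recalls the scalar result, and Section \ref{s:main} states our theorems. Global existence is proved in Section \ref{s:global}. Explosion is proved in Section \ref{s:three} for three or more components and in Section \ref{s:two} for two components.

\subsection{Definitions}\label{s:def}

We write $(P_t)_{t\geq0}$ for the semigroup of $\frac12\Delta$ on $\T$ and $p_t$ for its kernel, so that $\|p_t\|_\infty\leq1+t^{-1/2}$. The Euclidean norm is $|\cdot|$ and the norm of $L^q(\T)$ is $\|\cdot\|_q$. We put $\langle f,g\rangle=\int_\T fg\,\dx x$. Quadratic variation and covariation are denoted by $[X]$ and $[X,Y]$. Throughout, $\sigma$ is locally Lipschitz and $u_0:\T\to\R^n$ is deterministic and continuous.

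\begin{definition}[solution]
A solution of \eqref{e:she} is a continuous adapted field $u$, defined up to a stopping time $\zeta$, such that
\[
u_t(x)=P_tu_0(x)+\int_0^t\!\!\int_\T p_{t-s}(x-y)\sigma(u_s(y))\,W(\dx s,\dx y),\qquad t<\zeta.
\]
Here $\zeta=\lim_{k\to\infty}\zeta_k$, where $\zeta_k=\inf\{t:\|u_t\|_\infty\geq k\}$. We say that explosion is impossible if $\bbP\{\zeta<\infty\}=0$, and that it is certain if $\bbP\{\zeta<\infty\}=1$.
\end{definition}

By truncation and the theory for Lipschitz coefficients (Walsh \cite{Wa86}), there is a unique solution, and it has the strong Markov property. We define its \emph{total mass} and its \emph{clock} by
\[
\bar u_t=\int_\T u_t(x)\,\dx x,\qquad \tau_t=\int_0^t\!\!\int_\T\sigma(u_s(x))^2\,\dx x\,\dx s.
\]
We write $\dot\tau_t$ for the derivative of the clock and $\tau_\zeta=\lim_{t\uparrow\zeta}\tau_t$.

\begin{proposition}[martingales]\label{p:mart}
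Let $\phi:\T\to[0,1]$ be measurable and $T>0$. For $t\leq T$ and $t<\zeta$,
\[
\langle u_t,P_{T-t}\phi\rangle=\langle u_0,P_T\phi\rangle+\int_0^t\!\!\int_\T P_{T-s}\phi(y)\,\sigma(u_s(y))\,W(\dx s,\dx y).
\]
The coordinates of this local martingale are orthogonal, and the quadratic variation of each grows at a rate of at most $\dot\tau_t$. Moreover, on an enlarged probability space there is a Brownian motion $B$ in $\R^n$ with
\[
\bar u_t=B_{\tau_t},\qquad t<\zeta.
\]
\end{proposition}

\begin{proof}
The formula follows from the stochastic Fubini theorem. For $\phi=1$ all coordinates have quadratic variation $\tau$, so the last claim is the Dambis--Dubins--Schwarz theorem; see \cite[Chapter V]{RY99}.
\end{proof}

\subsection{Explosion in the scalar case}\label{s:scalar}

We record the scalar result for comparison. It is not used in our proofs.

\begin{theorem}[one component \cite{Mu91,Mu00,Sa25}]
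Consider the scalar equation with coefficient $u^\gamma$ on a bounded interval, with continuous initial data $u_0\geq0$, $u_0\not\equiv0$.
\begin{enumerate}[(i)]
\item If $1\leq\gamma\leq3/2$, then explosion is impossible.
\item If $\gamma>3/2$, then explosion has positive probability.
\end{enumerate}
\end{theorem}

\begin{remark}
The boundary conditions depend on the reference. They are of Dirichlet type in \cite{Mu00} and periodic in \cite{Sa25}.
\end{remark}

\subsection{Our Main Result}\label{s:main}

\begin{theorem}[power coefficients]\label{t:main}
Let $n\geq2$, $\gamma>1$ and $\sigma(u)=|u|^\gamma$. If $u_0\not\equiv0$, then explosion is certain.
\end{theorem}

For $\gamma=1$ the coefficient is Lipschitz and solutions are global. The critical exponent is therefore $1$ for all $n\geq2$.

\begin{theorem}[integral test]\label{t:test}
Let $L:[0,\infty)\to[0,\infty)$ be nondecreasing and positive on $(0,\infty)$, and put
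\[
\mathcal I(L)=\int_1^\infty\frac{\dx r}{r\,L(r)^4}.
\]
\begin{enumerate}[(i)]
\item Let $n\geq1$ and $\sigma(u)\leq(1+|u|)L(|u|)$. If $\mathcal I(L)=\infty$, then explosion is impossible.
\item Let $n\geq3$, $\sigma(u)\geq|u|L(|u|)$ and $u_0\not\equiv0$. If $\mathcal I(L)<\infty$, then explosion is certain.
\end{enumerate}
\end{theorem}

For example, if $n\geq3$ and $\sigma(u)=|u|(\log(e+|u|))^\beta$ with $\beta\geq0$, then nonzero solutions explode exactly when $\beta>1/4$. Without the space variable the threshold would be $1/2$.

The case $n=2$ of Theorem \ref{t:main} is the heart of the paper. For $1<\gamma\leq3/2$ neither the scalar heat equation nor the planar diffusion explodes, but their combination does. The difficulty is that the total mass is a time-changed planar Brownian motion and keeps returning to every neighborhood of the origin. We show that on such a return the mass may be small only because of cancellation, so that the field itself is large and keeps the clock running. Each occurrence of this kind gives a gain in the expected logarithm of the mass. We do not know whether Theorem \ref{t:test}(ii) also holds for $n=2$.

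Several ingredients are classical. The total mass is already the main tool in \cite{Mu91}. Part (i) of Theorem \ref{t:test} uses the level crossing method of \cite{DKZ19,Sa22,CFHS25}, and we include it to show that part (ii) is sharp. The proof of part (ii) applies the usual Lyapunov function for transience (see Khasminskii \cite{Kh12}) to a negative Sobolev norm. The gain in the planar case comes from the well known fact that the logarithm of the modulus of planar Brownian motion is a strict local martingale.

\section{Proof of Theorem \ref{t:test}(i): Explosion Impossible}\label{s:global}

Replacing $L$ by $\max\{L,1\}$, we may assume that $L\geq1$.

\begin{lemma}[crossing a level]\label{l:cross}
There is a constant $C_0$, depending only on $n$, with the following property. Let $1\leq A<k$, $\|u_0\|_\infty\leq A$ and $\lambda=L(k)$. Then
\[
\bbP\{\zeta_k\leq t\}\leq C_0(A\lambda/k)^8\exp(C_0\lambda^4t),\qquad t\leq1.
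\]
\end{lemma}

\begin{proof}
Let $v$ solve the heat equation with initial condition $u_0$ and noise $\Sigma\dot W$, where $\Sigma_s=\sigma(u_s)\one_{\{s<\zeta_k\}}$. Then $v=u$ up to time $\zeta_k$, and $\Sigma\leq\lambda(1+|v|)$. Since $\Sigma$ is bounded,
\[
F=\sup_{t,x}e^{-\beta t}\bigl(\E|v_t(x)|^8\bigr)^{1/4}
\]
is finite for all $\beta>0$. The Burkholder and Minkowski inequalities give
\[
F\leq2A^2+C\lambda^2(1+F)\int_0^\infty e^{-\beta s}(1+s^{-1/2})\,\dx s.
\]
If $\beta$ is a sufficiently large multiple of $\lambda^4$, this yields $F\leq5A^2$. We now use the standard maximal inequality for the stochastic convolution, which follows from the factorization method \cite{DZ14} for every exponent larger than $6$:
\[
\E\sup_{s\leq t}\|v_s-P_su_0\|_\infty^8\leq C\int_0^t\!\!\int_\T\E\,\Sigma_s(y)^8\,\dx y\,\dx s,\qquad t\leq1.
\]
The right side is at most $C\lambda^8A^8e^{4\beta t}$, and Markov's inequality completes the proof.
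\end{proof}

\begin{proof}[Proof of Theorem \ref{t:test}(i)]
Put $k_j=\exp(2^j)$, $\lambda_j=L(k_{j+1})$ and $s_j=\min\{1,2^j/(C_0\lambda_j^4)\}$. The integral of $r^{-1}L(r)^{-4}$ over $[k_{j+1},k_{j+2}]$ is at most $2^{j+1}\lambda_j^{-4}$. Hence $\sum_js_j=\infty$. The indices with $\lambda_j>k_j^{1/2}$ make a finite contribution to this sum, so the sum over $\mathcal J=\{j:\lambda_j\leq k_j^{1/2}\}$ diverges as well.

For $j\in\mathcal J$ with $k_j>\|u_0\|_\infty$, Lemma \ref{l:cross} and the strong Markov property give
\[
\bbP\{\zeta_{k_j}<\infty,\ \zeta_{k_{j+1}}-\zeta_{k_j}\leq s_j\}\leq C_0\exp(-3\cdot2^j).
\]
By the Borel--Cantelli lemma, $\zeta=\infty$ almost surely.
\end{proof}

\section{Proof of Theorem \ref{t:test}(ii): Explosion with Three or More Components}\label{s:three}

\subsection{Preparations}

The first lemma reduces both explosion results to initial conditions of large total mass.

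\begin{lemma}[reduction to large mass]\label{l:red}
Let $n\geq2$ and $\sigma(u)\geq|u|L(|u|)$, with $L$ nondecreasing and positive on $(0,\infty)$. Let $u_0\not\equiv0$.
\begin{enumerate}[(i)]
\item On $\{\zeta=\infty\}$ we have $\tau_\infty=\infty$ and $\sup_t|\bar u_t|=\infty$, almost surely.
\item If $\sup\{\bbP_v\{\zeta=\infty\}:|\bar v|\geq M\}\to0$ as $M\to\infty$, then explosion is certain. Here $\bbP_v$ is the law of the solution started at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integral of $|u_t|$ over the set $\{|u_t|\geq|\bar u_t|/2\}$ is at least $|\bar u_t|/2$. By the Cauchy--Schwarz inequality,
\[
\dot\tau_t\geq\tfrac14|\bar u_t|^2L(|\bar u_t|/2)^2.
\]
We have $\tau_t>0$ for $t>0$, and almost surely $B_\theta\neq0$ for all $\theta>0$. On the event $\{\zeta=\infty,\ \tau_\infty<\infty\}$ the mass would converge to $B_{\tau_\infty}\neq0$. Then $\dot\tau_t$ would stay bounded away from zero for large $t$, which is a contradiction. Since $B$ is unbounded, (i) follows. For (ii), apply the strong Markov property at the first time that $|\bar u_t|\geq M$.
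\end{proof}

For $\ell>0$ let $G_\ell=(1-\ell^2\Delta)^{-1}$ and define
\[
N_\ell(v)=\int_\T v\cdot G_\ell v\,\dx x=\sum_{k\in\Z}\frac{|\hat v(k)|^2}{1+4\pi^2\ell^2k^2}.
\]
This is nonincreasing in $\ell$, and $|\bar v|^2\leq N_\ell(v)\leq\|v\|_2^2$. By Poisson summation,
\[
g_\ell:=\sum_{k\in\Z}\frac1{1+4\pi^2\ell^2k^2}=\frac1{2\ell}\sum_{j\in\Z}e^{-|j|/\ell}\geq\frac1{2\ell}.
\]

\begin{lemma}[growth of a negative Sobolev norm]\label{l:sob}
Let $n\geq3$ and $\sigma(u)\geq|u|L(|u|)$. Let $A>0$, $\lambda=L(A)$ and $\ell=16\lambda^{-2}$. Then
\[
\exp(\lambda^4t/1024)\,N_\ell(u_t)^{-1/4}
\]
is a local supermartingale as long as $t<\zeta$ and $N_\ell(u_t)\geq2A^2$.
\end{lemma}

\begin{proof}
Write $N=N_\ell(u_t)$. We apply It\^o's formula to each Fourier coefficient and sum; all series converge before $\zeta_k$. This gives
\[
\dx N=\Bigl(\int_\T u_t\cdot\Delta G_\ell u_t\,\dx x+ng_\ell\dot\tau_t\Bigr)\dx t+\dx\mathcal M_t,
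\]
where $\mathcal M$ is a local martingale. The integral is at least $-\ell^{-2}\|u_t\|_2^2$. By the Cauchy--Schwarz inequality $|G_\ell u_t(y)|^2\leq g_\ell N$, and therefore
\[
\dx[\mathcal M]_t=4\int_\T|G_\ell u_t|^2\sigma(u_t)^2\,\dx y\,\dx t\leq4g_\ell N\dot\tau_t\,\dx t.
\]
So the drift of $N^{-1/4}$ is at most
\[
-\tfrac14N^{-5/4}\Bigl((n-\tfrac52)g_\ell\dot\tau_t-\ell^{-2}\|u_t\|_2^2\Bigr).
\]
If $N\geq2A^2$, then $\dot\tau_t\geq\lambda^2(\|u_t\|_2^2-A^2)\geq\frac12\lambda^2\|u_t\|_2^2$. The expression in the large brackets is then at least
\[
\Bigl(\frac{\lambda^2}{8\ell}-\frac1{\ell^2}\Bigr)\|u_t\|_2^2=\frac{\lambda^4}{256}\|u_t\|_2^2\geq\frac{\lambda^4}{256}N.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:test}(ii)}

For $j\geq0$ put $\lambda_j=L(e^j)$ and $\ell_j=16\lambda_j^{-2}$. Let $t_0=0$ and $t_{j+1}=t_j+1024\lambda_j^{-4}$. Since $\mathcal I(L)<\infty$, the limit $t_\infty=\lim_jt_j$ is finite. For $t\in[t_j,t_{j+1})$ with $t<\zeta$, define
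\[
Y_t=\exp\Bigl(j+\frac{t-t_j}{t_{j+1}-t_j}\Bigr)N_{\ell_j}(u_t)^{-1/4}.
\]
Let $S$ be the first time $t<t_\infty\wedge\zeta$ at which $N_{\ell_j}(u_t)\leq2e^{2j}$, where $j$ is the index with $t\in[t_j,t_{j+1})$. Put $S=\infty$ if there is no such time.

The sequence $\ell_j$ is nonincreasing, so $Y$ can only jump downwards. By Lemma \ref{l:sob}, $Y$ stopped at $S$ is a nonnegative local supermartingale. We have $Y_0\leq|\bar u_0|^{-1/2}$, and $Y_S\geq2^{-1/4}$ on $\{S<\infty\}$. Hence
\[
\bbP\{S<\infty\}\leq2^{1/4}|\bar u_0|^{-1/2}.
\]
On $\{S=\infty\}$ we have $\|u_{t_j}\|_\infty^2>2e^{2j}$ whenever $t_j<\zeta$, and so $\zeta\leq t_\infty$. Lemma \ref{l:red}(ii) finishes the proof. \qed

\section{Proof of Theorem \ref{t:main}: Explosion with Two Components}\label{s:two}

For $n\geq3$, Theorem \ref{t:main} follows from Theorem \ref{t:test}(ii) with $L(r)=r^{\gamma-1}$. In this section $n=2$, $\sigma(u)=|u|^\gamma$ and
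\[
M:=|\bar u_0|\geq1.
\]
The letters $c$ and $C$ denote positive constants that depend only on $\gamma$. For $z,z'\in\R^2$ we write $z\wedge z'=z_1z_2'-z_2z_1'$.

\subsection{Preparations}

By Jensen's inequality,
\begin{equation}\label{e:jensen}
\dot\tau_t=\|u_t\|_{2\gamma}^{2\gamma}\geq|\bar u_t|^{2\gamma}.
\end{equation}
Since $B$ does not hit the origin, the clock is strictly increasing. Let $t(\theta)$ be its inverse, with $t(\theta)=\zeta$ for $\theta\geq\tau_\zeta$. By Lemma \ref{l:red}(i), $t(\theta)$ is finite for every $\theta$. We call $\theta$ the \emph{clock time} and $t(\theta)$ the \emph{real time}.

We will mostly parametrize processes by clock time. Let $(\G_\theta)$ be the time-changed filtration, enlarged so that $B$ continues as a $(\G_\theta)$-Brownian motion after $\tau_\zeta$. Stopping times denoted by $\rho$ refer to this filtration. Every other martingale that we use in clock time has quadratic variation at most $\dx\theta$ in each coordinate. It therefore has a limit at $\tau_\zeta$ if $\tau_\zeta<\infty$, and we keep it constant afterwards.

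We briefly explain the idea. As long as $B$ stays away from $0$ and $\infty$, the process $\log|B|$ is a martingale, and we gain nothing. If the clock slowed down whenever $B$ is small, this would be the whole story. Suppose, however, that $B$ is very small at a moment when the clock is sure to advance quickly by an amount of order $R^2$. Then $B$ quickly returns to size $R$, and $\log|B|$ has increased. The following definition describes such a guarantee.

\begin{definition}[reserve]
Let $\rho$ be a finite stopping time and $R,T>0$. A \emph{reserve of size $R$ and duration $T$ at $\rho$} is a continuous real martingale $(m_\theta)_{\theta\geq\rho}$, with $m_\rho=0$ and $\dx[m]\leq\dx\theta$, such that
\[
t(\theta)-t(\rho)\leq T\quad\text{whenever }\rho\leq\theta\leq\rho+R^2\text{ and }m>-R\text{ on }[\rho,\theta).
\]
\end{definition}

We also use this notion on events in $\G_\rho$. On $\{\rho\geq\tau_\zeta\}$ real time has stopped, so $m=0$ is a reserve of any size and duration.

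\begin{lemma}[spending a reserve]\label{l:spend}
Suppose that there is a reserve of size $R$ and duration $T$ at $\rho$. Then there is a stopping time $\rho'\in[\rho,\rho+R^2]$ such that $t(\rho')-t(\rho)\leq T$ and
\[
\E\bigl[|B_{\rho'}|^{-\alpha}\,\big|\,\G_\rho\bigr]\leq(256/R)^\alpha,\qquad0<\alpha\leq\tfrac12.
\]
\end{lemma}

\begin{proof}
By conditioning and Brownian scaling we may take $\rho=0$ and $R=1$. Put $r_\theta=1+\min_{\theta'\leq\theta}m_{\theta'}$ and
\[
\rho'=1\wedge\inf\{\theta:|B_\theta|\geq r_\theta/16\}.
\]
Then $m>-1$ on $[0,\rho')$, so $t(\rho')-t(0)\leq T$.

Let $H_j$ be the first time at which $r=2^{-j}$, and put $s_j=4^{-j}/16$. If $H_{j+1}\leq\rho'$, then either $H_{j+1}\leq H_j+s_j$ or $|B_{H_j+s_j}|\leq2^{-j}/16$. Given $\G_{H_j}$, the first event has probability at most $1/4$, by Doob's inequality. The second has probability at most $1/32$, because a planar Gaussian vector with covariance $sI$ lies in a given disc of radius $x$ with probability at most $x^2/(2s)$. Hence $\bbP\{H_j\leq\rho'\}\leq2^{-j}$.

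If $|B_{\rho'}|\leq2^{-j}/16$, then either $H_j\leq\rho'$ or $|B_1|\leq2^{-j}/16$. It follows that $\bbP\{|B_{\rho'}|\leq x\}\leq64x$ for all $x>0$. Thus $\E|B_{\rho'}|^{-1/2}\leq16$, and Jensen's inequality gives the claim.
\end{proof}

When $\gamma<3/2$ we also need to control the clock over short periods of real time. For $0<h\leq1$, $t\leq h$ and $t<\zeta$, let
\[
Q_t=\int_t^h\|P_{s-t}u_t\|_{2\gamma}^{2\gamma}\,\dx s.
\]
This is the amount by which the clock would advance before time $h$ if the noise were switched off at time $t$. Since $\gamma<3/2$,
\begin{equation}\label{e:pi}
\Pi_h:=\Bigl(\int_0^h\|p_s\|_{2\gamma}^{2\gamma}\,\dx s\Bigr)^{1/\gamma}\leq Ch^{(3-2\gamma)/(2\gamma)}.
\end{equation}

\begin{lemma}[predicted clock]\label{l:Q}
Let $1<\gamma<3/2$. Then $Q_t+\tau_t=Q_0+\mathcal N_t+\mathcal A_t$, where $\mathcal N$ is a continuous local martingale, $\mathcal A$ is continuous and nondecreasing, both start at $0$, and
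\[
\dx[\mathcal N]\leq4\gamma^2\Pi_hQ^{2-1/\gamma}\,\dx\tau,\qquad \dx\mathcal A\leq2\gamma^2\Pi_hQ^{1-1/\gamma}\,\dx\tau.
\]
\end{lemma}

\begin{proof}
For fixed $(s,x)$, the process $Y_t(s,x)=P_{s-t}u_t(x)$, $t\leq s$, is a local martingale with integrand $p_{s-t}(x-y)\sigma(u_t(y))$ and terminal value $u_s(x)$. With $f(z)=|z|^{2\gamma}$ we have
\[
Q_t+\tau_t=\int_0^h\!\!\int_\T f(Y_{t\wedge s}(s,x))\,\dx x\,\dx s.
\]
The function $f$ is $C^2$, with $|\nabla f(z)|=2\gamma|z|^{2\gamma-1}$ and $\frac12\Delta f(z)=2\gamma^2|z|^{2\gamma-2}$. Apply It\^o's formula for each $(s,x)$ and integrate. The stochastic Fubini theorem applies before $\zeta_k$, since $|Y|\leq k$ there. By H\"older's inequality, for every $y$,
\begin{align*}
\int_t^h\!\!\int_\T p_{s-t}(x-y)\,|Y_t(s,x)|^{2\gamma-1}\,\dx x\,\dx s&\leq\Pi_h^{1/2}Q_t^{1-1/(2\gamma)},\\
\int_t^h\!\!\int_\T p_{s-t}(x-y)^2\,|Y_t(s,x)|^{2\gamma-2}\,\dx x\,\dx s&\leq\Pi_hQ_t^{1-1/\gamma}.
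\end{align*}
These are the required bounds.
\end{proof}

\subsection{Construction of a reserve}

The next proposition produces a reserve of size comparable to $M$ that is hardly affected by the radial motion of $B$. It is uniform in the shape of $u_0$.

\begin{proposition}[transversal reserve]\label{p:res}
There are a number $R\in[cM,M]$, a finite stopping time $\rho_1$ and an event $F_1\in\G_{\rho_1}$ with $\bbP(F_1)\geq1/2$ such that:
\begin{enumerate}[(a)]
\item $|B_\theta-B_0|\leq M/48$ for $\theta\leq\rho_1$, and $t(\rho_1)\leq CM^{2-2\gamma}$.
\item On $F_1$ there is a reserve $m$ of size $R$ and duration $CM^{2-2\gamma}$ at $\rho_1$. With $e=B_{\rho_1}/|B_{\rho_1}|$, it satisfies
\[
|\dx[m,e\cdot B]|\leq\frac R{6M}\,\dx\theta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: waiting for the mass to spread.} Put $R_1=M/1000$. If $\gamma\geq3/2$, we set $h=0$ and $\rho_0=0$, let $F_0$ be the sure event, and go to Step 2.

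Let $\gamma<3/2$. Define $\ell\leq1$ by $\ell^{3-2\gamma}M^{2\gamma-2}=1$, and put $h=\eps_1\ell^2$. By \eqref{e:pi},
\[
\kappa:=R_1^{2-2/\gamma}\Pi_h\leq C\eps_1^{(3-2\gamma)/(2\gamma)}.
\]
Fix $\eps_1=\eps_1(\gamma)\leq1$ so small that $\sqrt\kappa\leq1/24000$. Note that $h\leq M^{2-2\gamma}$.

Suppose first that $Q_0\geq R_1^2$. Decreasing $h$, which only decreases $\kappa$, we may assume that $Q_0=R_1^2$. Let $r=R_1^{1-1/\gamma}Q^{1/(2\gamma)}$, so that $r_0=R_1$. We stop $r$ when it reaches $R_1/2$ and denote its martingale part by $m$. By Lemma \ref{l:Q} and It\^o's formula, in clock time, $\dx[m]\leq\kappa\,\dx\theta$ and
\[
\dx r\geq\dx m-\Bigl(\frac r{2\gamma Q}+\frac{(2\gamma-1)\kappa}{2r}\Bigr)\dx\theta\geq\dx m-\frac4{R_1}\,\dx\theta.
\]
Here we used $r/Q=R_1^{-1}(r/R_1)^{1-2\gamma}\leq4/R_1$. Put $R=R_1/4$. As long as $\theta\leq R^2$ and $m>-R$, we have $r>R_1/2$. Since $Q$ vanishes at real time $h$, the process $m$ is a reserve of size $R$ and duration $h$ at $0$. Moreover
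\[
|\dx[m,e\cdot B]|\leq\sqrt\kappa\,\dx\theta\leq\frac R{6M}\,\dx\theta.
\]
In this case the proposition holds with $\rho_1=0$.

From now on suppose that $Q_0<R_1^2$. Let $S$ be the minimum of $h$, $\zeta$ and the first real time at which $Q=16R_1^2$. Put $\rho_0=\tau_S$, and let $F_0$ be the event that $S=h\wedge\zeta$. Before $S$, Lemma \ref{l:Q} gives $\dx\mathcal A\leq\frac12\dx\tau$. So $Q+\tau/2$ is a nonnegative local supermartingale, and
\begin{equation}\label{e:wait}
\bbP(F_0^c)\leq\tfrac1{16},\qquad\E\rho_0\leq2R_1^2.
\end{equation}
Since $\|P_su_0\|_{2\gamma}$ is nonincreasing in $s$, we also have
\begin{equation}\label{e:flat}
\|P_hu_0\|_\infty\leq Ch^{-1/(4\gamma)}\|P_{h/2}u_0\|_{2\gamma}\leq Ch^{-3/(4\gamma)}M^{1/\gamma}\leq CM/\ell.
\end{equation}
The bounds \eqref{e:wait} hold trivially for $\gamma\geq3/2$.

\emph{Step 2: two arcs.} Put $v=P_hu_0$ and $\eps_0=1/200$, and define
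\[
\mu(w)=\sup_x|\langle P_{\eps_0w^2}v,\one_{[x,x+w]}\rangle|.
\]
Then $\mu(1/4)\geq M/4$ and $\mu(w)\leq w\|v\|_\infty$. Let $w$ be the largest number of the form $2^{-j}\leq1/4$ with $\mu(w/2)<M/12$. Then $\mu(w)\geq M/12$, and
\begin{equation}\label{e:super}
w^{3-2\gamma}M^{2\gamma-2}\geq c.
\end{equation}
Indeed, this is obvious for $\gamma\geq3/2$, while for $\gamma<3/2$ we have $w\geq c\ell$ by \eqref{e:flat}.

Let $I$ be an arc of length $w$ that attains $\mu(w)$, and let $J$ be the concentric arc of length $3w$. With $T=h+\eps_0w^2$, define for $t\leq T$
\[
\phi_t=P_{T-t}\one_I,\quad\phi'_t=P_{T-t}\one_J,\qquad b_t=\langle u_t,\phi_t\rangle,\quad b'_t=\langle u_t,\phi'_t\rangle.
\]
We keep $b$ and $b'$ constant after real time $T$. The arcs $I$ and $J$ consist of two and six arcs of length $w/2$, and additional smoothing is an average over translations. Therefore
\begin{equation}\label{e:init}
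M/12\leq|b_0|\leq M/6,\qquad|b'_0|\leq M/2.
\end{equation}
Every point is at distance at least $w/2$ from $I$ or from the complement of $J$. By Chebyshev's inequality, for $h\leq t\leq T$ and all $y$,
\begin{equation}\label{e:alt}
\phi_t(y)\leq\tfrac1{48}\qquad\text{or}\qquad\phi'_t(y)\geq\tfrac{47}{48}.
\end{equation}
Finally, H\"older's inequality gives $\dot\tau_t\geq(3w)^{1-2\gamma}\max\{|b_t|,|b'_t|\}^{2\gamma}$ for $t\leq T$. Consider a clock interval of length at most $\xi M^2$ during which $\max\{|b|,|b'|\}\geq\beta M$. By \eqref{e:super}, the real time before $T$ that elapses during it is at most
\begin{equation}\label{e:time}
\xi\beta^{-2\gamma}(3w)^{2\gamma-1}M^{2-2\gamma}\leq C\xi\beta^{-2\gamma}w^2.
\end{equation}

\emph{Step 3: a local mass turns away from the total mass.} We now use clock time. Fix $\eps_2=\eps_2(\gamma)\leq1/1000$ so small that the right side of \eqref{e:time} is at most $\eps_0w^2/3$ for $\xi=\eps_2^2$ and $\beta=1/16$. Put $q=\eps_2M^2/96$ and
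\[
D=|B-B_0|^2+|b-b_0|^2+|b'-b'_0|^2,\qquad X=b\wedge B,\qquad X'=b'\wedge B.
\]
Let $\rho_1$ be the smallest of the following five times:
\begin{enumerate}[(1)]
\item $\rho_0$ on $F_0^c$, and $\infty$ on $F_0$;
\item the first time at which $D=(M/48)^2$;
\item $\rho_0+\eps_2^2M^2$;
\item the first time $\theta\geq\rho_0$ at which $X^2+X'^2\geq q^2$;
\item $\tau_\zeta$.
\end{enumerate}
Up to $\rho_1$ we have $|b|\geq M/16$, by \eqref{e:init}. So \eqref{e:time} shows that $t(\rho_1)\leq h+\eps_0w^2/3$ and $t(\rho_1)\leq CM^{2-2\gamma}$. This proves (a).

Let $F_1$ be the event that $\rho_1$ equals none of the times (1), (2), (3). By \eqref{e:wait}, alternative (1) has probability at most $1/16$. Since $D_\theta-6\theta$ is a local supermartingale, alternative (2) has probability at most
\[
6\,(48/M)^2\,\E\rho_1\leq6\cdot48^2\cdot3\cdot10^{-6}<\tfrac1{16}.
\]
To estimate alternative (3), note that different coordinates of $b$, $b'$ and $B$ are orthogonal. Hence $X$ and $X'$ are local martingales. In real time,
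\[
\dx[X]+\dx[X']=\int_\T\bigl(|b-\phi(y)B|^2+|b'-\phi'(y)B|^2\bigr)\sigma(u(y))^2\,\dx y\,\dx t.
\]
Between $\rho_0$ and $\rho_1$ the real time lies in $[h,T]$, and
\[
|b|\geq\tfrac3{48}M,\qquad|b'|\leq\tfrac{25}{48}M,\qquad\tfrac{47}{48}M\leq|B|\leq\tfrac{49}{48}M.
\]
By \eqref{e:alt}, the sum of squares in the integrand is then at least $(M/48)^2$ for every $y$. So $\dx[X]+\dx[X']\geq(M/48)^2\dx\theta$ on this interval. Optional stopping gives
\[
\E(\rho_1-\rho_0)^+\leq(48q/M)^2=\eps_2^2M^2/4,
\]
and alternative (3) has probability at most $1/4$. Altogether $\bbP(F_1)\geq1/2$.

\emph{Step 4: the reserve.} Put $\beta=\eps_2/400$. Fix $\eta=\eta(\gamma)\leq\beta$ so small that the right side of \eqref{e:time} is at most $\eps_0w^2/3$ for $\xi=\eta^2$ and this $\beta$. Let $R=\eta M$.

On $F_1\cap\{\rho_1=\tau_\zeta\}$ we take $m=0$. On the rest of $F_1$, alternative (4) holds. Then one of $b$, $b'$, which we call $b^*$, satisfies
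\[
|b^*_{\rho_1}\wedge e|\geq\frac q{\sqrt2\,|B_{\rho_1}|}\geq2\beta M.
\]
Put $m_\theta=\pm(b^*_\theta-b^*_{\rho_1})\wedge e$, with the sign of $b^*_{\rho_1}\wedge e$. Then $\dx[m]\leq\dx\theta$. Also $[m,e\cdot B]=0$, because $m$ is driven by the component of the noise orthogonal to $e$. As long as $m>-R$ we have $|b^*|\geq\beta M$. By \eqref{e:time}, a further clock time $R^2$ then takes real time at most $\eps_0w^2/3$, so $T$ is not reached, and also at most $CM^{2-2\gamma}$. This proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We now let $B$ run towards the origin while the reserve stays intact. This has a small probability, but one that does not depend on $u_0$.

\begin{proposition}[one cycle]\label{p:cycle}
There are constants $\alpha,\delta\in(0,1)$, depending only on $\gamma$, and a finite stopping time $\rho$ such that
\[
t(\rho)\leq CM^{2-2\gamma}\qquad\text{and}\qquad\E|B_\rho|^{-\alpha}\leq(1-\delta)M^{-\alpha}.
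\]
\end{proposition}

\begin{proof}
Take $R$, $\rho_1$, $F_1$ and $m$ from Proposition \ref{p:res}. Put $a=R/1024$ and $s=a^2/16$. On $F_1$, let $\rho_2$ be the minimum of $\rho_1+s$ and the first time after $\rho_1$ at which $|B|\in\{a,2M\}$. Off $F_1$, let $\rho_2=\rho_1$. Up to $\rho_2$ we have $cM\leq|B|\leq2M$, and $t(\rho_2)\leq CM^{2-2\gamma}$ by \eqref{e:jensen}. Define
\[
F_2=F_1\cap\{|B_{\rho_2}|=a\}\cap\{m>-R/2\text{ on }[\rho_1,\rho_2]\}.
\]

We claim that $\bbP(F_2)\geq p$ for some $p=p(\gamma)>0$. Condition on $\G_{\rho_1}$ and suppose that $F_1$ occurs. Let $\tilde\bbP$ be the Girsanov transform under which $B$ has drift $-B_{\rho_1}/s$ on $[\rho_1,\rho_1+s]$. For $0\leq\theta\leq s$,
\[
B_{\rho_1+\theta}=(1-\theta/s)B_{\rho_1}+\tilde B_\theta,
\]
where $\tilde B$ is a $\tilde\bbP$-Brownian motion. By Proposition \ref{p:res}(b), on this interval $m$ differs from a $\tilde\bbP$-martingale $\tilde m$ by at most $|B_{\rho_1}|R/(6M)\leq R/4$. By Doob's inequality, the event
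\[
\{\sup|\tilde B|<a\}\cap\{\sup|\tilde m|<R/4\}
\]
has $\tilde\bbP$-probability at least $3/4$, and it implies $F_2$. The second moment of the Girsanov density is $\exp(|B_{\rho_1}|^2/s)\leq C$. The claim now follows from the Cauchy--Schwarz inequality and $\bbP(F_1)\geq1/2$.

On $F_2$ the process $m-m_{\rho_2}$ is a reserve of size $R/2$ and duration $CM^{2-2\gamma}$ at $\rho_2$, since $s+R^2/4\leq R^2$. On $F_2$ let $\rho$ be the stopping time given by Lemma \ref{l:spend} for this reserve. Off $F_2$ let $\rho=\rho_2$. Then $t(\rho)\leq CM^{2-2\gamma}$. For $\alpha\leq1/2$ we have on $F_2$
\[
\E\bigl[|B_\rho|^{-\alpha}\,\big|\,\G_{\rho_2}\bigr]\leq(512/R)^\alpha=2^{-\alpha}|B_{\rho_2}|^{-\alpha}.
\]
Let $Z=\log(|B_{\rho_2}|/M)$. Then $|Z|\leq C$, and $\E Z=0$ because $\log|z|$ is harmonic off the origin. Moreover $Z<0$ on $F_2$. Hence
\[
M^\alpha\,\E|B_\rho|^{-\alpha}\leq\E e^{-\alpha Z}-(1-2^{-\alpha})p\leq1+C\alpha^2-p\alpha/2.
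\]
For sufficiently small $\alpha$ the right side is less than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} for $n=2$]
Put $K=(1-\delta)^{-1/\alpha}>1$. We apply Proposition \ref{p:cycle} repeatedly, using the strong Markov property. All choices in its proof can be made measurably in the initial state. We obtain stopping times $0=\theta_0\leq\theta_1\leq\cdots$ and masses $M_k=|B_{\theta_k}|$. We end the iteration as soon as $\theta_k\geq\tau_\zeta$ or $M_k<K^k$. Until then
\[
t(\theta_{k+1})-t(\theta_k)\leq CM_k^{2-2\gamma}\leq CK^{-k(2\gamma-2)}.
\]
Thus all the real times $t(\theta_k)$ are bounded by a constant $T_*=T_*(\gamma)$.

The sequence $(K^k/M_k)^\alpha$, stopped at the end of the iteration, is a nonnegative supermartingale. So with probability at least $1-M^{-\alpha}$ it never exceeds $1$. On this event there are two possibilities. If $\theta_k\geq\tau_\zeta$ for some $k$, then $\zeta=t(\theta_k)\leq T_*$. Otherwise $|\bar u_{t(\theta_k)}|\geq K^k$ for all $k$, and again $\zeta\leq T_*$. We have shown that
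\[
\bbP\{\zeta>T_*\}\leq|\bar u_0|^{-\alpha}\qquad\text{whenever }|\bar u_0|\geq1.
\]
The theorem follows from Lemma \ref{l:red}(ii).
\end{proof}

\begin{remark}
Step 3 in the proof of Proposition \ref{p:res} needs both space and a second component. Without the space variable there is no local mass that could turn away from the total mass. With one component there is no direction in which it could turn.
\end{remark}

\end{document}
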